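\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\Pos}{\mathcal P}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\QED}{\ {\bf QED}}

\begin{document}

\title{\bf Determinants of amalgamated free sums,\\
and a gluing formula for hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the Fuglede--Kadison determinant of a sum of two operators which
are free with amalgamation over an arbitrary tracial von Neumann algebra.
Each summand contributes a convex function on a cone of positive operators,
and the logarithm of the determinant is found by minimizing over this cone.
For a positive summand the function is a globally defined primitive of the
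R-transform. No invertibility is assumed.

We deduce an exact gluing formula for $L^2$-torsion along subspaces which are
not $L^2$-acyclic. In dimension three it says that hyperbolic volume obeys the
gluing rules of a topological field theory over the semiring $(\min,+)$.
A surface $S$ has an associated metric space $\Pos(S)$, an irreducible manifold
$A$ with incompressible boundary $S$ determines a convex function $V_A$ on
$\Pos(S)$, and $\Vol(A_1\cup_S A_2)=\inf(V_{A_1}+V_{A_2})$.
\end{abstract}

\section*{Introduction}

In \cite{NSS}, Nica, Shlyakhtenko and Speicher asked for effective ways of
computing the distribution of a matrix from that of its entries. They solved
the problem for R-cyclic matrices, and showed that R-cyclicity is the same as
freeness from the scalar matrices, with amalgamation over the diagonal. Their
question thus belongs to a general one. Given two algebras which are free over
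a subalgebra $\B$, and an operator built from them, one wants to compute from
the two algebras separately:

(a) the moments of the operator;

(b) the dimension of its kernel;

(c) its Fuglede--Kadison determinant $\Delta$, and hence its Brown measure.

For (a) there are the operator-valued R-transform \cite{V1,S} and
subordination \cite{Bi,V2,BMS}. For (b) see \cite{BBL}. The difficulty in (c)
is that $0$ usually lies in the spectrum, where the R-transform series is of no
use and the subordination functions may degenerate. Exact formulas are known
for R-diagonal elements \cite{HL}, and for matrix-valued semicircular elements,
by Mai and Speicher \cite{MS} and by Kargin \cite{K}. In the semicircular case
the answer involves a geodesically convex minimization. For $\B=\mathbb C$,
and outside the spectrum, there are variational formulas of Arizmendi and
Johnston \cite{AJ} and of Concetti, Belius and Genovese \cite{CBG}. These works
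are the closest predecessors of our first theorem.

That theorem answers (c) for every tracial $\B$. In its simplest case it says
that if $x_1,x_2\geq0$ are free over $\B$ and $\tau(1)=1$, then
\begin{equation}\tag{I}
\log\Delta(x_1+x_2)=\inf_g\,
\bigl[\,r_{x_1}(g)+r_{x_2}(g)-\log\Delta(g)-1\,\bigr].
\end{equation}
Here $g$ runs over the positive invertible elements of $\B$. The function $r_x$
is geodesically convex and depends only on the $\B$-valued distribution of $x$.
For an R-cyclic matrix it is a continuation, to the whole positive cone, of
the integrated determining series of \cite{NSS}. The general statement is
Theorem 2.3. Section 3 shows how it covers non-selfadjoint sums and arbitrary
polynomials.

Infinite-dimensional $\B$ and singular operators are exactly what occurs in
topology. The $L^2$-torsion of a space is a combination of Fuglede--Kadison
determinants, and for a hyperbolic 3-manifold it equals $-1/6\pi$ times the
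volume \cite{LS}. It is additive when one glues along an $L^2$-acyclic subspace
\cite{L,HuL}, just as volume is additive under gluing along incompressible
tori \cite{So}. Along a surface of higher genus volume is not additive, and
the usual sum formula contains a Mayer--Vietoris determinant which involves
both halves at once. Our first theorem separates the two halves.

The resulting gluing formula is Theorem 5.1, which holds for cell complexes of
any dimension. Here is its content for 3-manifolds (Theorem 6.2). Let $\Pos(S)$
be the cone of invariant inner products on the first $L^2$-homology of the
universal cover of a surface $S$. A compact orientable irreducible manifold $A$
with incompressible boundary $S$ determines a convex function
$V_A:\Pos(S)\to[0,\infty)$, and for every gluing we have
\begin{equation}\tag{II}
\Vol(A_1\cup_S A_2)=\inf_{g\in\Pos(S)}\bigl[\,V_{A_1}(g)+V_{A_2}(g)\,\bigr].
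\end{equation}
The same rule computes the function $V$ of a manifold obtained by gluing only
some of the boundary components. The function of a cylinder is an explicit
metric on $\Pos(S)$, and the volume of a mapping torus is exactly the infimal
displacement of its monodromy in this metric. Two known volume inequalities,
those of Agol, Storm and Thurston \cite{AST} and of Kojima and McShane
\cite{KM}, follow from these identities in a few lines.

Section 1 collects the analytic tools. The functions attached to cell complexes
are constructed in Section 4, they are glued in Section 5, and Section 6 treats
dimension three.

\section*{1. Basic facts about determinants and amalgamation}

\head{1.1 Framework.}
Fix a von Neumann algebra with a faithful normal finite trace. By a {\em module}
we mean a finitely generated Hilbert module over it, and by an {\em operator}
a bounded module map. The algebra $\End(H)$ of a module $H$ has a canonical
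trace $\tau$ with $\tau(1)=\dim H$. We do not normalize it. A tracial
$W^*$-probability space $(\M,\tau)$ is the case $H=L^2(\M)$.

For a von Neumann algebra $\B$ we denote by $\B_+$ its positive cone, and by
$\Pos(\B)$ the set of invertible elements of $\B_+$. Subalgebras are unital
and weakly closed.

\head{1.2 Determinants.}
For $x\in\End(H)$ put
\[
\ell(x)=\log\Delta(x)=\tau(\log|x|)\in[-\infty,\infty).
\]
This is $-\infty$ if $x$ has a kernel. One has $\ell(xy)=\ell(x)+\ell(y)$, and
$\ell$ of a block triangular operator is the sum of $\ell$ over the diagonal
blocks (see \cite{HS}, Section 2). Also $\ell(1+k^*k)=\ell(1+kk^*)$ for every
operator $k$ between two modules. For $y\geq0$,
\begin{equation}\tag{1.1}
\ell(y)=\inf_{h\in\Pos(\End H)}\bigl[\,\tau(hy)-\ell(h)-\dim H\,\bigr].
\end{equation}
To see this, apply $\log s\leq s-1$ to $h^{1/2}yh^{1/2}$, and then take
$h=(y+\varepsilon)^{-1}$. Consequently $\ell$ is increasing, concave and
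weak$^*$ upper semicontinuous on the positive cone. In particular it is
continuous along decreasing sequences.

\head{1.3 Geometric means.}
For $g_0,g_1\in\Pos(\B)$ and $0\leq t\leq1$ put
\[
g_0\#_tg_1=g_0^{1/2}\bigl(g_0^{-1/2}g_1g_0^{-1/2}\bigr)^tg_0^{1/2}.
\]
A function $F$ on $\Pos(\B)$ will be called {\em convex} if
$F(g_0\#_tg_1)\leq(1-t)F(g_0)+tF(g_1)$. For $F=\ell$ equality holds.

We use two standard facts \cite{An,KA}. First,
$g_0\#_tg_1\leq(1-t)g_0+tg_1$. Second, for a completely positive map $\Psi$,
\begin{equation}\tag{1.2}
\Psi(h_0)\leq g_0,\quad\Psi(h_1)\leq g_1
\quad\Longrightarrow\quad\Psi(h_0\#_th_1)\leq g_0\#_tg_1 .
\end{equation}
For $t=1/2$ this holds because $g_0\#_{1/2}g_1$ is the largest selfadjoint $x$
with $\left[\begin{smallmatrix}g_0&x\\x&g_1\end{smallmatrix}\right]\geq0$.
Iteration and continuity give the other values of $t$.

\head{1.4 Freeness.}
Let $\B\subset\M_1,\M_2\subset\End(H)$ be subalgebras, with trace-preserving
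expectations $E$ onto $\B$ and $E_i$ onto $\M_i$. They are {\em free over $\B$}
if $E$ vanishes on every product whose factors belong alternately to
$\M_1\cap\ker E$ and $\M_2\cap\ker E$.

The next proposition is the subordination theorem \cite{Bi,V2,BMS} at a real
point outside the spectrum. We include a proof, based on the resolvent
calculation of Haagerup and Lehner \cite{H,Le}.

\head{1.5 Proposition.}
Let $\M_1,\M_2$ be free over $\B$, let $y_i\in\Pos(\M_i)$, and put
$g_0=E((y_1+y_2)^{-1})$. There are $w_1,w_2\in\B_+$ such that
\begin{gather}
E((y_i+w_i)^{-1})=g_0,\qquad w_1+w_2=g_0^{-1},\tag{1.3}\\
\ell(y_1+y_2)=\ell(y_1+w_1)+\ell(y_2+w_2)+\ell(g_0).\tag{1.4}
\end{gather}

\head{Proof.}
For $t\geq0$ define
\[
S_t=t+y_1+y_2,\qquad g(t)=E(S_t^{-1}),\qquad w_i(t)=E_i(S_t^{-1})^{-1}-y_i .
\]
These functions are real analytic near $[0,\infty)$, and
$E((y_i+w_i(t))^{-1})=g(t)$. Since $S_t\geq t+y_i$, we have $w_i(t)\geq t$.
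We claim that
\begin{equation}\tag{1.5}
w_i(t)\in\B,\qquad w_1(t)+w_2(t)-t=g(t)^{-1}.
\end{equation}
By analyticity it is enough to prove this for large $t$.

Let $R=\max_i\|y_i\|$, and for $v\in\B$ with $\|v-t\|\leq4R$ put
$\theta_i(v)=E((y_i+v)^{-1})^{-1}-v$. Expanding the resolvent gives
$\theta_i(v)=E(y_i)+O(1/t)$, uniformly in $v$. By Cauchy's estimate, the map
\[
(v_1,v_2)\mapsto(t+\theta_2(v_2),\ t+\theta_1(v_1))
\]
is a contraction of the set $\{\|v_1-t\|\leq2R,\ \|v_2-t\|\leq2R\}$ when $t$ is
large. Let $(v_1,v_2)$ be its fixed point, and let $F=v_1+v_2-t$. Then
$E((y_i+v_i)^{-1})=F^{-1}$. Hence $c_i=1-F(y_i+v_i)^{-1}$ belongs to
$\M_i\cap\ker E$, and its norm is $O(1/t)$. We have
\[
S_tF^{-1}=(1-c_1)^{-1}+(1-c_2)^{-1}-1=(1-c_1)^{-1}(1-c_1c_2)(1-c_2)^{-1},
\]
and therefore
\[
FS_t^{-1}=(1-c_2)\sum_{m\geq0}(c_1c_2)^m\,(1-c_1).
\]
By freeness, $E_i$ annihilates every alternating word in $c_1,c_2$ except $1$
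and $c_i$. Thus $E_i(S_t^{-1})=F^{-1}(1-c_i)=(y_i+v_i)^{-1}$. This shows that
$w_i(t)=v_i$, and proves (1.5).

By (1.5), the derivative of $\ell(y_1+w_1(t))+\ell(y_2+w_2(t))+\ell(g(t))$ is
\[
\tau\bigl(g\,[\,w_1'+w_2'-(g^{-1})'\,]\bigr)=\tau(g)=\frac{d}{dt}\ell(S_t).
\]
Both functions equal $\dim H\cdot\log t+o(1)$ at infinity, so they coincide.
Now set $t=0$.\QED

\section*{2. Potentials and the determinant formula}

\head{2.1 Definition.}
Let $\B\subset\End(H)$ be a subalgebra. Let $K$ be another module, let
$a\in\End(K)_+$, and let $f:H\to K$ be an operator. The {\em potential} of the
pair $(a,f)$ is the function
\begin{equation}\tag{2.1}
\Phi_{a,f}(g)=\sup_{w\in\B_+}\bigl[\,\ell(a+fwf^*)-\tau(gw)\,\bigr],
\qquad g\in\Pos(\B).
\end{equation}

\head{2.2 Lemma.}
(a) The supremum in (2.1) is attained at some $w$ with $0\leq w\leq g^{-1}$.
The potential is finite everywhere if $\ell(a+ff^*)>-\infty$, and is
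identically $-\infty$ otherwise.

(b) If $a_m\to a$ and $f_m\to f$ in norm, then
$\limsup_m\Phi_{a_m,f_m}(g)\leq\Phi_{a,f}(g)$.

(c) We have
\begin{equation}\tag{2.2}
\Phi_{a,f}(g)+\dim K=\inf\bigl\{\,\tau(ha)-\ell(h)\ :\
h\in\Pos(\End K),\ E(f^*hf)\leq g\,\bigr\}.
\end{equation}

(d) The potential is convex.

\head{Proof.}
(a) Replacing $f$ by $fg^{-1/2}$ and $w$ by $g^{1/2}wg^{1/2}$, we may assume that
$g=1$. Given $w\in\B_+$, let $w'=\min(w,1)$ and $k=w-w'$, and let $e$ be the
support projection of $k$. Put $y=a+\varepsilon+fw'f^*$. Since $e\leq w'$ we have
$fef^*\leq y$, and so $ef^*y^{-1}fe\leq e$. By (1.1) with $h=y^{-1}$,
\[
\ell(y+fkf^*)\leq\ell(y)+\tau(k\,ef^*y^{-1}fe)\leq\ell(y)+\tau(k).
\]
Letting $\varepsilon\to0$, we see that $w'$ gives at least as large a value in
(2.1) as $w$ does. The interval $[0,1]\subset\B$ is weak$^*$ compact, and the
expression in (2.1) is upper semicontinuous on it, so the supremum is attained.
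For the last assertion, compare $a+fwf^*$ with a multiple of $a+ff^*$.

(b) Choose maximizers $w_m\in[0,g^{-1}]$. Pass to a subnet along which the values
tend to their upper limit and $w_m\to w$ weak$^*$. Then
$a_m+f_mw_mf_m^*\to a+fwf^*$ weak$^*$, and upper semicontinuity applies.

(c) If $E(f^*hf)\leq g$ and $w\in\B_+$, then $\tau(hfwf^*)\leq\tau(gw)$. So
(1.1) gives the inequality $\leq$ in (2.2).

For the converse, let $w$ be a maximizer for the pair $(a+\varepsilon,f)$, and put
$h=(a+\varepsilon+fwf^*)^{-1}$. Differentiating at $w$ in all positive directions
gives $E(f^*hf)\leq g$. Differentiating along the ray through $w$ gives
$\tau(hfwf^*)=\tau(gw)$. Hence
\[
\tau(ha)-\ell(h)\leq\dim K-\tau(gw)+\ell(a+\varepsilon+fwf^*)
=\dim K+\Phi_{a+\varepsilon,f}(g).
\]
Let $\varepsilon\to0$ and use (b).

(d) Let $h_0,h_1$ satisfy the constraint in (2.2) for $g_0,g_1$ respectively.
By (1.2), $h_t=h_0\#_th_1$ satisfies it for $g_0\#_tg_1$. Moreover $\ell(h_t)$ is
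affine in $t$, and $\tau(h_ta)\leq(1-t)\tau(h_0a)+t\tau(h_1a)$. The claim
follows from (c).\QED

\head{2.3 Theorem.}
Let $\M_1,\M_2\subset\End(H)$ be free over $\B$. For $i=1,2$ let
$a_i\in\End(K_i)_+$ and $f_i:H\to K_i$ be such that
\begin{equation}\tag{2.3}
f_i^*(a_i+\varepsilon)^{-1}f_i\in\M_i\qquad\mbox{for all }\varepsilon>0.
\end{equation}
Then, as an equality in $[-\infty,\infty)$,
\begin{equation}\tag{2.4}
\ell\begin{bmatrix}a_1&0&f_1\\0&a_2&f_2\\-f_1^*&-f_2^*&0\end{bmatrix}
=\inf_{g\in\Pos(\B)}
\bigl[\,\Phi_{a_1,f_1}(g)+\Phi_{a_2,f_2}(g)+\ell(g)+\dim H\,\bigr].
\end{equation}

\head{Proof.}
Denote the matrix in (2.4) by $Q$, and the function being minimized by $J$.

\medskip
{\em Step 1.} For $y_i\in\Pos(\M_i)$ we show that
\begin{equation}\tag{2.5}
\ell(y_1+y_2)=\min_gI(g),\qquad
I(g)=\Phi_{y_1,1}(g)+\Phi_{y_2,1}(g)+\ell(g)+\dim H.
\end{equation}
Take $g_0,w_1,w_2$ from Proposition 1.5. By the first equation in (1.3), $w_i$ is
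a critical point of the concave function $w\mapsto\ell(y_i+w)-\tau(g_0w)$. So it
is a maximizer. The second equation in (1.3), together with (1.4), now gives
$I(g_0)=\ell(y_1+y_2)$.

Write an arbitrary $g\in\Pos(\B)$ as $g_0^{1/2}e^kg_0^{1/2}$ with $k=k^*\in\B$, and
let $g_t=g_0\#_tg=g_0^{1/2}e^{tk}g_0^{1/2}$. Using the same $w_1,w_2$ as test
elements in (2.1), we get
\[
I(g_t)\geq I(g_0)+\tau(1+tk-e^{tk})=I(g_0)-O(t^2).
\]
By convexity, $I(g_t)\leq I(g_0)+t\,(I(g)-I(g_0))$. Letting $t\to0$ shows that
$I(g)\geq I(g_0)$, which proves (2.5).

\medskip
{\em Step 2.} For $\varepsilon\geq0$ consider, on the module $K_i\oplus H$, the pair
\[
a_i^\varepsilon=\begin{bmatrix}a_i+\varepsilon&0\\0&1\end{bmatrix},\qquad
f_i^\varepsilon=\begin{bmatrix}f_i\\ \sqrt{\varepsilon/2}\end{bmatrix}.
\]
Let $J_\varepsilon$ be formed from these pairs in the same way as $J$, so that
$J_0=J$. For $\varepsilon>0$, the operator
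\[
x_i=f_i^*(a_i+\varepsilon)^{-1}f_i+\varepsilon/2
\]
belongs to $\Pos(\M_i)$ by (2.3). For $w\in\B_+$ we have
\begin{align}
\ell\bigl(a_i^\varepsilon+f_i^\varepsilon w(f_i^\varepsilon)^*\bigr)
&=\ell(a_i+\varepsilon)+\ell(1+w^{1/2}x_iw^{1/2})\tag{2.6}\\
&=\ell(a_i+\varepsilon)+\ell(x_i)+\ell(x_i^{-1}+w).\notag
\end{align}
Apply (2.5) to $y_i=x_i^{-1}$, and use $x_1(x_1^{-1}+x_2^{-1})x_2=x_1+x_2$. This
gives
\begin{equation}\tag{2.7}
\inf J_\varepsilon=\ell(a_1+\varepsilon)+\ell(a_2+\varepsilon)+\ell(x_1+x_2)
=\ell(Q+\varepsilon).
\end{equation}
The last equality holds because $x_1+x_2$ is the Schur complement of the first
two diagonal blocks of $Q+\varepsilon$.

\medskip
{\em Step 3.} We let $\varepsilon\to0$ in (2.7). Since $Q+Q^*\geq0$, the operators
\[
|Q+\varepsilon|^2=|Q|^2+\varepsilon(Q+Q^*)+\varepsilon^2
\]
decrease to $|Q|^2$. Hence $\ell(Q+\varepsilon)\to\ell(Q)$.

Dropping the term $\varepsilon/2$ from $x_i$ in the first line of (2.6) shows that
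this expression is at least $\ell(a_i+\varepsilon+f_iwf_i^*)$. Therefore
$J_\varepsilon\geq J$. By Lemma 2.2(b),
$\limsup_{\varepsilon\to0}J_\varepsilon(g)\leq J(g)$ for every $g$. These two facts
imply that $\inf J_\varepsilon\to\inf J$.\QED

\section*{3. Applications of Theorem 2.3}

Throughout this section $\M_1,\M_2\subset\End(H)$ are free over $\B$. For
$x\geq0$ we put
\[
r_x(g)=\Phi_{x,1}(g)+\ell(g)+\dim H.
\]

\head{3.1 Corollary.}
If $x_1\in\M_1$ and $x_2\in\M_2$ are positive, then
\[
\ell(x_1+x_2)=\inf_{g\in\Pos(\B)}
\bigl[\,r_{x_1}(g)+r_{x_2}(g)-\ell(g)-\dim H\,\bigr].
\]

\head{Proof.}
Take $a_i=x_i$ and $f_i=1$. Elementary row and column operations show that the
left-hand side of (2.4) is $\ell(x_1+x_2)$.\QED

\head{3.2 Corollary.}
Let $f_i:H\to K_i$ satisfy $f_i^*f_i\in\M_i$, and suppose that
$\dim K_1+\dim K_2=\dim H$. Then
\begin{equation}\tag{3.1}
\Delta(f_1^*f_1+f_2^*f_2)=\inf\frac{\Delta(g)}{\Delta(h_1)\Delta(h_2)},
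\end{equation}
where $g\in\Pos(\B)$ and $h_i\in\Pos(\End K_i)$ are subject to
$E(f_i^*h_if_i)\leq g$ for $i=1,2$.

\head{Proof.}
Take $a_i=0$, and let $f$ be the column with entries $f_1,f_2$. The left-hand
side of (2.4) is $\frac12\ell(f^*f)+\frac12\ell(ff^*)$. By the hypothesis on
dimensions this equals $\ell(f^*f)$. On the right-hand side use (2.2).\QED

\head{3.3 Remark (Brown measures).}
Let $y_1\in\M_1$ and $y_2\in\M_2$ be arbitrary. The algebras $M_2(\M_i)$ are free
over $M_2(\B)$. Apply Corollary 3.2 on $H\oplus H$ to the rows
\[
f_1=[\,1\ \ \ y_1-\lambda\,],\qquad f_2=[\,1\ \ -y_2\,].
\]
The left-hand side of (3.1) becomes $\Delta(y_1+y_2-\lambda)^2$. So the
logarithmic potential of the Brown measure of $y_1+y_2$ is given, at every
$\lambda\in\mathbb C$, by a convex minimization over $\Pos(M_2(\B))$.

This covers every square matrix over the algebra generated by $\M_1$ and $\M_2$.
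Indeed, repeated use of the identity
\[
\ell(x+yz)=\ell\begin{bmatrix}x&y\\-z&1\end{bmatrix}
\]
replaces such a matrix by the sum of a matrix over $\M_1$ and a matrix
over $\M_2$.

\head{3.4 Remark (R-cyclic matrices).}
Let $x\geq0$, and let $R_x(b)=\sum_{m\geq1}k_m^{(\B)}(xb,\ldots,xb,x)$ be its
R-transform. If $g\in\Pos(\B)$ has small norm, then $w=g^{-1}-R_x(-g)$ is positive
and satisfies $E((x+w)^{-1})=g$, by \cite{V1,S}. So $w$ is a maximizer in (2.1).
It follows that $\frac{d}{ds}r_x(sg)=\tau(gR_x(-sg))$, and that $r_x(sg)\to0$ as
$s\to0$. For $\B=\mathbb C$, this primitive of the R-transform is familiar from
spherical integrals \cite{GM}.

Now let $x$ be a positive R-cyclic $d\times d$ matrix over a tracial
$W^*$-probability space. Let $\B=\D$ be the scalar diagonal, and normalize the
trace. Write $F_m$ for the part of degree $m$ of the determining series of $x$.
Theorem 7.2 of \cite{NSS} then gives, for small
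$g=\operatorname{diag}(g_1,\ldots,g_d)$,
\[
r_x(g)=-\frac1d\sum_{m\geq1}\frac1m\,F_m(-g_1,\ldots,-g_d).
\]
By Theorem 8.2 of \cite{NSS}, $x$ is free from the scalar matrices over $\D$. So
the determinant of $x$ plus a positive scalar matrix is given by a convex
minimization in the $d$ variables $\log g_j$.

\section*{4. Potentials of cell complexes}

\head{4.1 Notations.}
Let $X$ be a finite CW-complex, possibly disconnected, and let $\widetilde X$ be
the disjoint union of the universal covers of its components. The square-summable
cellular chains of $\widetilde X$ form a complex of modules over the direct sum
of the group von Neumann algebras of the components. Let $\partial_j$ be its
differentials, and let $\det'$ denote the determinant taken on the complement of
the kernel. As in \cite{L}, Chapter 3, $X$ is {\em of determinant class} if all
$\det'(\partial_j)$ are nonzero. Its $L^2$-torsion is then
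\[
\rho^{(2)}(X)=-\sum_j(-1)^j\log{\det}'(\partial_j).
\]
Determinant class is automatic if the fundamental groups are sofic \cite{ES},
and in particular if they are residually finite.

Fix $n\geq0$. We call $X$ {\em admissible} if it is of determinant class and its
reduced $L^2$-homology vanishes in all degrees other than $n$. We then denote by
$H(X)$ the module of harmonic $n$-chains, and put
\[
b(X)=\dim H(X),\qquad\Pos(X)=\Pos(\End H(X)).
\]
Thus $\Pos(X)$ is the set of invariant inner products on $H(X)$ which are
equivalent to the cellular one. It is a single point if $X$ is $L^2$-acyclic.
For $h\in\Pos(X)$ put
\[
T(X)=2(-1)^n\rho^{(2)}(X),\qquad T(X;h)=T(X)-\ell(h).
\]
The second quantity is the torsion computed with the inner product $h$ on
homology; compare \cite{CFM}.

A homotopy equivalence $\phi:X\to X'$ preserves admissibility and induces a
bijection $\phi_*:\Pos(X)\to\Pos(X')$. If $\phi$ is simple, its mapping cone has
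torsion zero, and \cite{L}, Theorem 3.35, gives
\begin{equation}\tag{4.1}
T(X';\phi_*h)=T(X;h).
\end{equation}

\head{4.2 Induction.}
Let $Z\subset X$ be an admissible subcomplex, each component of which is
$\pi_1$-injective. The preimage of $Z$ in $\widetilde X$ is a disjoint union of
copies $\widetilde Z_e$ of universal covers of components of $Z$. Its harmonic
$n$-chains form the induced module
\[
\ind H(Z)=\bigoplus_eH_e ,
\]
where $H_e$ consists of the harmonic chains on $\widetilde Z_e$. An operator on
$H(Z)$ acts on every copy. This identifies $\End H(Z)$ with the subalgebra of
block diagonal operators in $\End(\ind H(Z))$. The trace-preserving expectation
$E$ onto this subalgebra deletes the off-diagonal blocks. Induction preserves
traces, hence also dimensions, determinants and potentials.

\head{4.3 Definition.}
A {\em piece} is a pair $(X,Z)$ of admissible complexes in which every component
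of $Z$ is $\pi_1$-injective in $X$. Let $f:\ind H(Z)\to H(X)$ be induced by
inclusion. The {\em potential of the piece} is the function on $\Pos(Z)$ given by
\begin{equation}\tag{4.2}
W_{X,Z}(g)=\inf\bigl\{\,T(X;h)\ :\ h\in\Pos(X),\ E(f^*hf)\leq g\,\bigr\}
-\tfrac12T(Z;g).
\end{equation}

\medskip
The constraint says that the inclusion of each single copy $\widetilde Z_e$
induces a contraction from $(H_e,g)$ to $(H(X),h)$. So one measures the torsion
of $X$ with inner products of the largest determinant which the boundary allows.
If $Z$ is empty and $X$ is $L^2$-acyclic, then $W_{X,Z}=T(X)$.

For $g,g'\in\Pos(Z)$ we will use the distance
\[
d(g,g')=\tau\bigl(\,\bigl|\log(g^{-1/2}g'g^{-1/2})\bigr|\,\bigr).
\]

\head{4.4 Proposition.}
(a) The potential of a piece is convex. With $\B=\End H(Z)$, it equals
\begin{equation}\tag{4.3}
W_{X,Z}(g)=T(X)+b(X)+\Phi_{0,f}(g)-\tfrac12T(Z;g).
\end{equation}

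(b) It is additive under disjoint unions. It is invariant under maps of pairs
which are simple homotopy equivalences on both $X$ and $Z$.

(c) Let $\phi:Z\to Z'$ be a cellular simple homotopy equivalence of admissible
complexes, with mapping cylinder $C$. Then
\[
W_{C,Z\sqcup Z'}(g,g')=\tfrac12\,d(\phi_*g,g').
\]

\head{Proof.}
Part (a) follows from Lemma 2.2. Part (b) follows from (4.1) and the description
of the constraint by contractions.

For (c), identify $H(C)$ with $H(Z')$ and put $g''=\phi_*g$. By (4.1),
\[
W_{C,Z\sqcup Z'}(g,g')=\tfrac12\ell(g'')+\tfrac12\ell(g')
-\sup\{\ell(h):h\leq g'',\ h\leq g'\}.
\]
After a congruence we may assume that $g''=1$ and $g'=e^k$. Let $p$ be the spectral
projection of $k$ for $[0,\infty)$. The element $h_0=p+(1-p)e^k$ satisfies both
constraints. Any other such $h$ satisfies
\[
\tau(h_0^{-1}h)=\tau(ph)+\tau((1-p)e^{-k}h)\leq\tau(1),
\]
so $\ell(h)\leq\ell(h_0)$ by (1.1). The potential is therefore
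$\frac12\tau(k)-\tau((1-p)k)=\frac12\tau(|k|)$.\QED

\section*{5. The gluing formula for $L^2$-torsion}

\head{5.1 Theorem.}
Let $X=X_1\cup X_2$ be a union of subcomplexes with $X_1\cap X_2=Z$. Let
$Z_i\subset X_i$ be a subcomplex disjoint from $Z$, possibly empty. Suppose that
$(X_1,Z_1\sqcup Z)$ and $(X_2,Z\sqcup Z_2)$ are pieces, and that $X$ is admissible.
Then $(X,Z_1\sqcup Z_2)$ is a piece, and for all $g_i\in\Pos(Z_i)$,
\begin{equation}\tag{5.1}
W_{X,Z_1\sqcup Z_2}(g_1,g_2)=\inf_{g\in\Pos(Z)}
\bigl[\,W_{X_1,Z_1\sqcup Z}(g_1,g)+W_{X_2,Z\sqcup Z_2}(g,g_2)\,\bigr].
\end{equation}
In particular, if $Z_1=Z_2=\emptyset$ and $X$ is $L^2$-acyclic, then
\[
2(-1)^n\rho^{(2)}(X)=\inf_{g\in\Pos(Z)}\bigl[\,W_{X_1,Z}(g)+W_{X_2,Z}(g)\,\bigr].
\]

\medskip
By the normal form theorem for graphs of groups, the components of $X_i$ are
$\pi_1$-injective in $X$. So $(X,Z_1\sqcup Z_2)$ is a piece, and we may induce all
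modules up to $X$. Put
\[
H=\ind H(Z),\qquad K_i=\ind H(X_i),\qquad\B=\End H(Z)\subset\End(H).
\]
Group the summands $H_e$ of $H$ according to the component of the preimage of $X_i$
which contains $\widetilde Z_e$. Let $\M_i\subset\End(H)$ consist of the operators
which are block diagonal for this coarser decomposition. We need two lemmas.

\head{5.2 Lemma.}
The algebras $\M_1$ and $\M_2$ are free over $\B$.

\head{Proof.}
Form the graph whose vertices of type $i$ are the components of the preimage of
$X_i$ in $\widetilde X$, and whose edges are the $\widetilde Z_e$. It is a forest,
because the components of $\widetilde X$ are simply connected. An element of
$\M_i\cap\ker E$ maps $H_e$ into the sum of those $H_{e'}$ for which $e'\neq e$ and
$e'$ shares with $e$ its vertex of type $i$. An alternating product of such
elements therefore follows paths without backtracking. Such a path cannot return
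to $e$, so the diagonal blocks of the product vanish.\QED

\head{5.3 Lemma.}
Let $0\to H\xrightarrow{f}K\xrightarrow{q}L\to0$ be a weakly exact sequence of
modules, with $\ell(f^*f)$ and $\ell(qq^*)$ finite. For every $a\in\End(K)_+$,
\[
\ell\begin{bmatrix}a&f\\-f^*&0\end{bmatrix}=\ell(f^*f)-\ell(qq^*)+\ell(qaq^*).
\]

\head{Proof.}
The polar decompositions of $f$ and $q$ identify $K$ with $H\oplus L$. The matrix
becomes
\[
\begin{bmatrix}a_{11}&a_{12}&|f|\\a_{21}&a_{22}&0\\-|f|&0&0\end{bmatrix}.
\]
Exchanging the first and last columns makes it triangular. So its value of $\ell$
is $\ell(f^*f)+\ell(a_{22})$. Finally, $qaq^*=|q^*|\,a_{22}\,|q^*|$.\QED

\head{Proof of Theorem 5.1.}
Let $f_i:H\to K_i$ and $j_i:\ind H(Z_i)\to K_i$ be induced by inclusion.

\medskip
{\em Step 1: the Mayer--Vietoris sequence.}
Since $Z$, $X_1$, $X_2$ and $X$ are admissible, this sequence reduces to a weakly
exact sequence
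\[
0\to H\xrightarrow{\ f\ }K_1\oplus K_2\xrightarrow{\ q\ }H(X)\to0,\qquad
f=\begin{bmatrix}f_1\\-f_2\end{bmatrix}
\]
(\cite{L}, Theorem 1.21). In particular,
\begin{equation}\tag{5.2}
b(X)=b(X_1)+b(X_2)-b(Z).
\end{equation}
We use the sum formula for a short exact sequence of chain complexes of
determinant class (\cite{L}, Theorem 3.35(1)). It says that the homology sequence
is of determinant class as well, and that torsion is additive up to the torsion of
the homology sequence and the torsions of the short sequences in each degree. The
latter vanish here, since on each cell of $Z$ the two maps contribute cancelling
factors $\sqrt2$. Thus $\ell(f^*f)$ and $\ell(qq^*)$ are finite, and
\begin{equation}\tag{5.3}
T(X)=T(X_1)+T(X_2)-T(Z)+\ell(f^*f)-\ell(qq^*).
\end{equation}

\medskip
{\em Step 2: separating the two sides.}
Let $U$ be the weak$^*$ compact convex set of pairs $u=(u_1,u_2)$ with
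$u_i\in\End H(Z_i)$ and $0\leq u_i\leq g_i^{-1}$. For $u\in U$ put
$a_i=j_iu_ij_i^*$. Both $a_i$ and $f_i$ respect the decomposition by components of
the preimage of $X_i$. Hence (2.3) holds, and by Lemma 5.2 we may apply
Theorem 2.3 to the pairs $(a_1,f_1)$ and $(a_2,-f_2)$. The sign of $f_2$ does not
affect the potential.

The map induced by the inclusion of $Z_1\sqcup Z_2$ in $X$ is
$j=q\,(j_1\oplus j_2)$. So Theorem 2.3, Lemma 5.3 and (5.3) give
\begin{equation}\tag{5.4}
T(X)+\ell(juj^*)-\sum_i\tau(g_iu_i)
=T(X_1)+T(X_2)-T(Z)+b(Z)+\inf_g\Lambda(u,g),
\end{equation}
where
\[
\Lambda(u,g)=\ell(g)+\sum_i\bigl[\,\Phi_{j_iu_ij_i^*,\,f_i}(g)-\tau(g_iu_i)\,\bigr].
\]

\medskip
{\em Step 3: exchanging supremum and infimum.}
We show that
\begin{equation}\tag{5.5}
\sup_{u\in U}\,\inf_g\Lambda(u,g)=\inf_g\,\sup_{u\in U}\Lambda(u,g),
\end{equation}
by the argument of Ky Fan \cite{F}. The function
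$\ell(j_iu_ij_i^*+f_iwf_i^*)$ is jointly concave and weak$^*$ upper semicontinuous
in $(u_i,w)$. By Lemma 2.2(a), $w$ may be confined to a compact convex set which
does not depend on $u$. Hence $\Lambda(\cdot,g)$ is concave and upper
semicontinuous. By Lemma 2.2 again, $\Lambda(u,\cdot)$ is convex, and the set $U_0$
of those $u$ for which $\Lambda(u,g)$ is finite does not depend on $g$. If $U_0$ is
empty, both sides of (5.5) are $-\infty$. Assume that it is not.

Let $c$ be a real number larger than the left-hand side of (5.5). The open sets
$\{u:\Lambda(u,g)<c\}$ cover $U$. Choose $g^{(1)},\ldots,g^{(m)}$ giving a finite
subcover. The convex set
\[
\bigl\{\,y\in\mathbb R^m:\mbox{ for some }u\in U_0,\
y_k\leq\Lambda(u,g^{(k)})\mbox{ for all }k\,\bigr\}
\]
is disjoint from $[c,\infty)^m$. A separating hyperplane provides a probability
vector $(\lambda_k)$ with $\sum_k\lambda_k\Lambda(u,g^{(k)})\leq c$ for all
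$u\in U_0$. Taking weighted geometric means of the $g^{(k)}$ successively, we
obtain a single $g$ such that
\[
\Lambda(u,g)\leq\sum_k\lambda_k\Lambda(u,g^{(k)})\leq c
\qquad\mbox{for all }u\in U_0 .
\]
This proves the inequality $\geq$ in (5.5). The other inequality always holds.

\medskip
{\em Step 4: conclusion.}
Take the supremum over $u\in U$ in (5.4). By Lemma 2.2(a), the left-hand side
becomes $T(X)+\Phi_{0,j}(g_1,g_2)$. By the same lemma,
\[
\sup_{u\in U}\Lambda(u,g)=\ell(g)+\sum_i\Phi_{0,[\,j_i\ f_i\,]}(g_i,g).
\]
Using (5.5) and (5.2), we arrive at
\begin{multline*}
T(X)+b(X)+\Phi_{0,j}(g_1,g_2)\\
=\inf_g\sum_i\Bigl[\,T(X_i)+b(X_i)+\Phi_{0,[\,j_i\ f_i\,]}(g_i,g)
-\tfrac12T(Z;g)\Bigr].
\end{multline*}
Subtract $\frac12T(Z_1;g_1)+\frac12T(Z_2;g_2)$ from both sides. In view of (4.3),
the result is (5.1).\QED

\head{5.4 Corollary.}
(a) Every piece satisfies $W_{X,Z}(g)\leq W_{X,Z}(g')+\frac12d(g,g')$.

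(b) Let $(X,Z\sqcup Z')$ be a piece, and let $\phi:Z\to Z'$ be a cellular simple
homotopy equivalence. Let $Y$ be obtained by attaching the mapping cylinder of
$\phi$ to $X$ along both ends. If $Y$ is $L^2$-acyclic and of determinant class,
then
\[
T(Y)=\inf_{g\in\Pos(Z)}W_{X,Z\sqcup Z'}(g,\phi_*g).
\]

\head{Proof.}
Attaching a collar to $Z$ does not change the potential, by Proposition 4.4(b).
So Theorem 5.1 and Proposition 4.4(c) give
$W_{X,Z}(g)=\inf_{g'}[\,W_{X,Z}(g')+\frac12d(g',g)\,]$, which proves (a). In the
situation of (b) they give
\[
T(Y)=\inf_{g,g'}\bigl[\,W_{X,Z\sqcup Z'}(g,g')+\tfrac12d(\phi_*g,g')\,\bigr].
\]
By (a), the best choice of $g'$ is $\phi_*g$.\QED

\section*{6. Hyperbolic volume as a field theory over $(\min,+)$}

\head{6.1 Notations.}
In this section $n=1$. Manifolds are compact and oriented, and gluing maps reverse
the boundary orientations. Surfaces have no sphere or disc components. By a
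{\em 3-dimensional piece} we mean a pair $(A,S)$ such that:

(i) $A$ is an irreducible 3-manifold, all of whose components have infinite
fundamental group;

(ii) $S\subset\partial A$ is a $\pi_1$-injective subsurface;

(iii) the rest of $\partial A$ consists of annuli and tori.

\noindent
This class is closed under gluing along components of $S$. If $S$ is empty, we
write $\Vol(A)$ for the total volume of the hyperbolic parts in the geometric
decomposition of $A$. For a hyperbolic manifold this is its usual volume.

We use three known facts. The $L^2$-Betti numbers of $A$ and of $S$ vanish outside
degree one \cite{LL}. Their fundamental groups are residually finite \cite{He}, so
they are of determinant class. Finally, if $S$ is empty, then
$\rho^{(2)}(A)=-\Vol(A)/6\pi$, by L\"uck and Schick \cite{LS} (see also \cite{L},
Theorem 4.3). These facts rely on geometrization. For manifolds obtained by
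gluing, Thurston's theorem for Haken manifolds suffices.

Thus $(A,S)$, once triangulated, is a piece in the sense of Definition 4.3. We set
\[
V_A=3\pi\,W_{A,S}.
\]
Homeomorphisms are simple homotopy equivalences. So $\Pos(S)$ and $V_A$ do not
depend on the triangulation.

\head{6.2 Theorem.}
For every 3-dimensional piece $(A,S)$, the function $V_A$ on $\Pos(S)$ is finite,
nonnegative, convex, and $\frac{3\pi}2$-Lipschitz for $d$. It is additive under
disjoint unions, and it has the following properties.

(a) If $S$ is empty, then $V_A=\Vol(A)$.

(b) If $(A_1,S_1\sqcup S)$ and $(A_2,S\sqcup S_2)$ are glued along $S$, then
\[
V_{A_1\cup_SA_2}(g_1,g_2)=\inf_{g\in\Pos(S)}
\bigl[\,V_{A_1}(g_1,g)+V_{A_2}(g,g_2)\,\bigr].
\]

(c) For a cylinder, $V_{S\times[0,1]}(g,g')=\frac{3\pi}2\,d(g,g')$.

(d) If $Y$ is obtained from $(A,S\sqcup S')$ by identifying $S$ with $S'$ through
a homeomorphism $\phi$, then
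\[
\Vol(Y)=\inf_{g\in\Pos(S)}V_A(g,\phi_*g).
\]

\head{Proof.}
Part (a) is the theorem of L\"uck and Schick, since $T=-2\rho^{(2)}$. Part (b) is
Theorem 5.1, whose hypotheses hold by Section 6.1. Part (c), convexity and
additivity are in Proposition 4.4. Part (d) and the Lipschitz bound are
Corollary 5.4.

Let $DA$ be the double of $A$ along $S$. The mirror image of $A$ has the same
potential as $A$, so (a) and (b) give
\begin{equation}\tag{6.1}
\inf_{g\in\Pos(S)}V_A(g)=\tfrac12\Vol(DA).
\end{equation}
Hence $V_A\geq0$. By Lemma 2.2(a), it is never $+\infty$.\QED

\medskip
If $A$ has a hyperbolic metric with totally geodesic boundary $S$, then (6.1) says
that the infimum of $V_A$ is the volume of this metric. At the other extreme,
parts (c) and (d) give the following.

\head{6.3 Corollary.}
For every orientation-preserving homeomorphism $\phi$ of a surface $S$, with
mapping torus $Y_\phi$,
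\[
\Vol(Y_\phi)=\frac{3\pi}2\,\inf_{g\in\Pos(S)}d(g,\phi_*g).
\]

\head{6.4 Remarks.}
1) The infimum of a sum is at least the sum of the infima. So Theorem 6.2(b) and
(6.1) give
\[
\Vol(A_1\cup_SA_2)\geq\tfrac12\Vol(DA_1)+\tfrac12\Vol(DA_2).
\]
This is the inequality of Agol, Storm and Thurston \cite{AST}, which they proved
using Ricci flow. Calegari, Freedman and Walker \cite{CFW} treat it as a
topological Cauchy--Schwarz inequality. Formula (II) supplies a pairing for which
it is the Cauchy--Schwarz inequality.

\medskip
2) Let $S$ be closed, and let $\phi$ be pseudo-Anosov with stretch factor $\lambda$.
Choose a conformal structure for which $\phi$ is $\lambda^2$-quasiconformal. Let
$g\in\Pos(S)$ be dual to the Hodge inner product on square-integrable harmonic
1-forms. Then $\lambda^{-2}g\leq\phi_*g\leq\lambda^2g$. Since $b(S)=|\chi(S)|$,
Corollary 6.3 gives
\[
\Vol(Y_\phi)\leq3\pi\,|\chi(S)|\log\lambda.
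\]
This is the inequality of Kojima and McShane \cite{KM}, with the same constant.
The relation between Lyapunov exponents and displacement of inner products, which
underlies the fibered case, appears in \cite{BN}, and for von Neumann algebras
in \cite{BHL}.

\medskip
3) We do not claim that the infimum in (II) is attained, and we do not recover the
rigidity statement of \cite{AST}. The cone $\Pos(S)$ is infinite-dimensional when
$\chi(S)<0$. It would be interesting to know whether the infimum can be restricted
to a finite-dimensional family of inner products which depends only on $S$.

\end{document}
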